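\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}\newcommand{\cD}{\mathcal D}\newcommand{\cG}{\mathcal G}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\title[C.L.T. for a tagged particle in lattice gases]{Central limit theorem for a tagged particle in lattice gases: a necessary and sufficient condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We consider finite range lattice gases on $\Z^d$ which allow nearest neighbor exchanges, preserve a product measure and have any number of conserved quantities. No reversibility, attractiveness or sector condition is assumed. We prove that a tagged particle converges to Brownian motion whenever $d\neq2$. For $d=2$ this holds if and only if the linearized Euler equations have no branch of modes which travels with the particle and changes its velocity. If such a branch exists, the particle escapes the diffusive scale and its variance lies between $ct\log\log t$ and $Ct\log t$. We also determine how the position of the particle depends on the initial configuration.
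\end{abstract}
\maketitle

\section{Introduction}

In a lattice gas, particles on $\Z^d$ jump and collide at rates which depend on the configuration nearby. Start the system in equilibrium with a particle at the origin, and let $X_t$ be the position of that particle at time $t$. One would like to know when $X_t$, centered and diffusively rescaled, converges to Brownian motion.

For reversible dynamics the answer is given by the theory of Kipnis and Varadhan \cite{KV}, see also \cite{Sp}. Without reversibility, most of what is known concerns simple exclusion. Kipnis \cite{K} treated nearest neighbor jumps on $\Z$, Varadhan \cite{V} mean zero jumps, and Sethuraman, Varadhan and Yau \cite{SVY} dimensions $d\ge3$. In the remaining cases, with a drift and $d\le2$, Sethuraman \cite{S} obtained diffusive bounds on the variance, but we know of no published limit theorem. These proofs rest on association inequalities, on a sector condition, or on the action of the exclusion generator on polynomials.

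For nearest neighbor exclusion on $\Z$, Ferrari and Fontes \cite{F,FF} showed that the fluctuations of $X_t$ come from the initial configuration. Gon\c{c}alves \cite{G}, with the method of \cite{JL}, derived this from the transport of the density fluctuation field along characteristics. Her approach suggests that for a general lattice gas the behavior of $X_t$ should be decided by the linearized Euler equations. Some condition on them is needed, since Alder and Wainwright \cite{AW} predicted that self-diffusion is anomalous in a plane fluid which conserves momentum. In this direction, superdiffusive lower bounds are known for the bulk diffusivity of a lattice gas \cite{LRY} and for diffusions in random incompressible flows \cite{TV2}.

In this paper we find the exact condition, for lattice gases with an invariant product measure and any number of conservation laws. The only obstruction is the one found by Alder and Wainwright: $d=2$, together with a branch of hydrodynamic modes which is at rest relative to the particle and changes its velocity. It cannot occur with fewer than three conserved quantities. In particular the tagged particle is Brownian for exclusion processes with speed change in every dimension, although for $d\le2$ their density fluctuations are typically superdiffusive \cite{LQSY,QV,M}.

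The proof has two main steps. First we show that, once $X_t$ is known to be tight on the diffusive scale, the Kipnis--Varadhan theorem holds for the environment seen from the particle, with no sector condition. The reason is that the error in the martingale approximation is almost the same for all particles within distance $\sqrt t$, whereas martingales attached to different particles are almost orthogonal. Thus the error is orthogonal to forward and backward martingales. Being itself a sum of such martingales, it vanishes. The use of a sublinear corrector here is borrowed from the theory of incompressible random environments \cite{O,KT}. Second, for $d=2$ the drift of the particle does not in general belong to $H_{-1}$. We correct it by solving the stationary linearized Euler equations in the frame of the particle, and this is where the condition appears.

Section 2 contains the statements, and section 3 introduces the environment process. In section 4 we estimate the cost of passing the tag from one particle to another, and in section 5 we deduce the C.L.T. for additive functionals. Section 6 proves a Boltzmann--Gibbs Principle in the frame of the particle. The Brownian limit is obtained in section 7 for $d\ge2$ and in section 8 for $d=1$. The last section treats the superdiffusive case.

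\section{Statement of Results}

Let $S$ be a finite set, $\pi$ a probability on $S$ with full support, and $\nu=\pi^{\otimes\Z^d}$. Fix a nonempty proper subset $S_*\subset S$. We say that $\eta\in S^{\Z^d}$ has a \emph{particle} at $x$ if $\eta(x)\in S_*$. The other states represent holes, or species which we do not tag. Write $n(x)=1\{\eta(x)\in S_*\}$, $\alpha=\pi(S_*)$, $(\tau_z\eta)(x)=\eta(x+z)$, $\tau_zf=f\circ\tau_z$ and $\Lambda_r=[-r,r]^d\cap\Z^d$.

A \emph{move} $m$ consists of a cube $W\subset\Z^d$, two patterns $a,a'\in S^W$, a rate $r>0$, and a bijection $\sigma_m$ from the sites occupied by particles in $a$ to those occupied in $a'$. When $\eta$ equals $a$ on $W$, this pattern is replaced by $a'$ at rate $r$, and the particle at $x$ goes to $\sigma_m(x)$. Call $\eta^m$ the new configuration, put $c_m(\eta)=r1\{\eta|_W=a\}$, and set $\sigma_m(x)=x$ outside $W$. The \emph{reversed move} goes from $a'$ to $a$, with rate $r\nu(a)/\nu(a')$ and bijection $\sigma_m^{-1}$.

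Our process $\eta_t$ performs all the translates of the moves in a finite family $\mathcal M_0$:
\[
Lf(\eta)=\sum_m c_m(\eta)[f(\eta^m)-f(\eta)].
\]
Any translation invariant finite range rates which conserve the particles can be written in this way. We assume:
\begin{itemize}
\item[(H1)] $\nu$ is invariant.
\item[(H2)] If $x,y$ are neighbors and $\eta(x)\ne\eta(y)$, some move or reversed move exchanges the contents of $x$ and $y$, particles included, and changes nothing else.
\item[(H3)] Join $s,s'\in S_*$ if some move turns a particle of state $s$ into one of state $s'$ without displacing it. This graph is connected.
\end{itemize}
Note that (H2) allows totally asymmetric rates, and that (H3) is void if $|S_*|=1$.

A function $\varphi:S\to\R$ is \emph{conserved} if $\sum_W\varphi(a(x))=\sum_W\varphi(a'(x))$ for every move. Let the components of $\xi:S\to\R^q$ be an orthonormal basis, in $L^2(\pi)$, of the centered conserved functions. Put $\xi_x=\xi(\eta(x))$ and define $\kappa\in\R^q$ by $n(x)-\alpha=\kappa\cdot\xi_x$. The linearized Euler equations are $\partial_tu+\sum_iA_i\partial_iu=0$, where
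\[
A_i=\sum_x x_i\,E_\nu\big[(L\xi_x)\,\xi_0^{T}\big].
\]
These matrices are symmetric (Lemma \ref{alg}).

Let $\nu_*$ be $\nu$ conditioned on $n(0)=1$, and let $E_*$ be its expectation. We write $\PP_*,\E_*$ and $\PP_\nu,\E_\nu$ for the process started from $\nu_*$ and from $\nu$. Under $\PP_*$, let $X_t$ be the position of the particle which starts at the origin. Its drift and mean velocity are
\[
b=\sum_mc_m\,\sigma_m(0),\qquad v=E_*[b].
\]
Finally, set
\[
B(k)=\sum_ik_i(A_i-v_iI),\qquad \beta_i=\alpha^{-1}(A_i-v_iI)\kappa .
\]
The kernel of $B(k)$ consists of the modes of wave vector $k$ which are at rest in the frame of velocity $v$. The vector $\beta_i$ is the gradient of $v_i$ with respect to the conserved densities.

\begin{definition}
The gas is \emph{resonant} if $d=2$ and, for a set of $k$ of positive Lebesgue measure, $\ker B(k)$ fails to be orthogonal to $\beta_1$ or to $\beta_2$.
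\end{definition}

\begin{theorem}\label{clt}
Suppose that the gas is not resonant, which is always the case if $d\ne2$. Under $\PP_*$, the process $(X_{tN}-vtN)/\sqrt N$ converges weakly in $D(\R^+,\R^d)$ to a Brownian motion with covariance $D=\lim_{t\to\infty}t^{-1}\mathrm{Cov}(X_t)$. If $d\ge2$, then $D$ is positive definite.
\end{theorem}

\begin{theorem}\label{super}
Suppose that the gas is resonant. Then, for every $A>0$,
\begin{equation}\label{escape}
\lim_{t\to\infty}\frac1t\int_0^t\PP_*\big(|X_s-vs|\le A\sqrt t\,\big)\,ds=0 .
\end{equation}
Moreover, there are $c,C>0$ such that for all large $t$,
\[
c\,t\log\log t\le\E_*|X_t-vt|^2\le C\,t\log t .
\]
\end{theorem}

Theorem \ref{clt} follows from a description of the dependence on the initial configuration. For $d\ge2$ put $I_t=0$. For $d=1$, let $w_1,\dots,w_q$ be orthonormal eigenvectors of $A_1$, with eigenvalues $\lambda_1,\dots,\lambda_q$, and put
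\[
I_t=-\frac1\alpha\sum_{l=1}^q(\kappa\cdot w_l)\sum_{0<y\le(v-\lambda_l)t}w_l\cdot\xi(\eta_0(y)),
\]
where $\sum_{0<y\le x}$ means $-\sum_{x<y\le0}$ if $x<0$.

\begin{theorem}\label{init}
If the gas is not resonant, there is a square integrable martingale $M$, which is an additive functional of the process seen from the particle, such that
\[
\E_*\Big[\sup_{s\le t}|X_s-vs-I_s-M_s|^2\Big]=o(t).
\]
If $d=1$ and the moves preserve the order of the particles, then $M=0$.
\end{theorem}

For nearest neighbor exclusion this is the formula of \cite{F} and \cite[Corollary 2.4]{G}.

\begin{corollary}
If $q\le2$, the tagged particle converges to Brownian motion in every dimension.
\end{corollary}
\begin{proof}
Let $d=2$. If $\det B\not\equiv0$, the kernel is trivial for almost every $k$. Otherwise all the $B(k)$ are symmetric of rank at most one, so they are multiples of a single matrix. For almost every $k$, $\ker B(k)$ is then the common kernel of the $A_i-v_iI$, which is orthogonal to $\beta_1$ and $\beta_2$.
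\end{proof}

Subject to (H2), this covers asymmetric exclusion with finite range jumps, and exclusion with speed change and Bernoulli invariant measures as in \cite{QV}.

\begin{example}
Here is a variant, with one particle per site, of the gas of \cite{EMY}. Let $d\ge2$, $S_*=\{\pm e_1,\dots,\pm e_d\}$, $S=S_*\cup\{0\}$ and $\pi(\pm e_i)=\alpha/2d$. Distinct contents of $x$ and $x+e_i$ are exchanged at rate $1+\frac12(\eta(x)-\eta(x+e_i))\cdot e_i$. Neighbors with velocities $(u,-u)$ switch to $(u',-u')$ at rate one, for each $u'\perp u$.

The conserved quantities are the mass $\varrho$ and the momentum $p$. Under a product measure, the mean current of $\varphi$ in direction $i$ is the covariance of $\varphi(\eta(0))$ and $\eta(0)\cdot e_i$. Hence $v=0$, and the linearized equations are
\[
\partial_t\varrho+(1-\alpha)\nabla\cdot p=0,\qquad \partial_tp+d^{-1}\nabla\varrho=0 .
\]
A mode with $\varrho=0$ and $p\perp k$ is at rest, and changes the velocity by $(1-\alpha)p/\alpha$. The tagged particle is therefore superdiffusive for $d=2$ and Brownian for $d\ge3$.
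\end{example}

We do not determine the exact order of the variance at resonance, and we do not treat invariant measures which are not product.

\section{The environment seen from the Tagged Particle}

Put $z_m=\sigma_m(0)$, $T_m\eta=\tau_{z_m}\eta^m$ and $\nabla_mu=u\circ T_m-u$. The process $\omega_t=\tau_{X_t}\eta_t$ has generator $\cL u=\sum_mc_m\nabla_mu$. Only finitely many moves have $z_m\ne0$. Thus $\cL$ is a bounded perturbation of a finite range generator, and local functions form a core \cite[Chapter I]{L}. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\nu_*)$.

\begin{lemma}
The measure $\nu_*$ is invariant and ergodic for $\omega_t$. The time reversal of $\omega_t$ is the environment process of the reversed moves.
\end{lemma}
\begin{proof}
Let $u$ be local and $f=n(0)u$. By translation invariance, and because $\sigma_m$ is a bijection,
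\[
\alpha E_*[\cL u]=\sum_{m\in\mathcal M_0}E_\nu\Big[c_m\sum_x\big(f(\tau_x\eta^m)-f(\tau_x\eta)\big)\Big]=E_\nu[Lf]=0 .
\]
Let $\cL^*$ be built from the reversed moves. The change of variables $T_m$ gives $\langle g,\cL u\rangle-\langle\cL^*g,u\rangle=E_*[\cL(gu)]=0$ for local $g$.

An invariant $u\in L^2(\nu_*)$ has $c_m\nabla_mu=0$ for all $m$. By (H2) and the Hewitt--Savage law it is a function of $\eta(0)$, and by (H3) it is constant.
\end{proof}

For $u$ in the domain $D(\cL)$, set
\[
\|u\|_1^2=\langle u,-\cL u\rangle=\tfrac12\sum_mE_*[c_m(\nabla_mu)^2].
\]
The generator $\cL^*$ has the same Dirichlet form. Let $\|h\|_{-1}$ be the supremum of $\langle h,u\rangle$ over local $u$ with $\|u\|_1\le1$, and let $H_{-1}$ be the set of $h\in L^2(\nu_*)$ for which it is finite. By the Riesz theorem, the functions $(\cL+\cL^*)g$ with $g$ local are dense in $H_{-1}$. Define also
\[
\tn f^2=\sup_{t>0}\frac1t\,\E_*\Big[\sup_{s\le t}\Big(\int_0^sf(\omega_r)\,dr\Big)^2\Big].
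\]
For any stationary Markov process whose generator and adjoint have a common core,
\begin{equation}\label{KV}
\tn h\le C\|h\|_{-1}
\end{equation}
with a universal constant, see \cite{SVY} and \cite[Lemma 2.4]{KLO}.

Given functions $\psi=(\psi_m)$, let $M^\psi$ be the compensated sum of jumps of size $\psi_m(\omega_{s-})$, made at the times $s$ at which $\omega$ performs the move $m$. It is a martingale with stationary increments, and $\E_*(M^\psi_t)^2=t\sum_mE_*[c_m\psi_m^2]$. We call it \emph{elementary} if the $\psi_m$ are local and only finitely many are nonzero. In that case $\sup_{s\le t}|M_s^\psi|$ is $O(\sqrt t)$ in $L^4$. We have
\begin{align}
u(\omega_t)-u(\omega_0)&=M_t^{\nabla u}+\int_0^t\cL u(\omega_s)\,ds,\qquad u\in D(\cL),\label{dynkin}\\
X_t-vt&=M^z_t+\int_0^t(b-v)(\omega_s)\,ds .\label{Xdec}
\end{align}
Applying \eqref{dynkin} and Doob's inequality on consecutive time intervals of length $\|u\|/\|\cL u\|$, we obtain
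\begin{equation}\label{supu}
\E_*\Big[\sup_{s\le t}u(\omega_s)^2\Big]\le C\big(\|u\|^2+t\|u\|\,\|\cL u\|\big).
\end{equation}
For fixed $u$ the left hand side is in fact $o(t)$, being bounded by the expected maximum of $\lceil t\rceil$ identically distributed integrable variables.

For a local $f$ with $E_*f=0$, let $\Pi f=\sum_xE_*[f\xi_x]\in\R^q$. The first assertion below is the Onsager relation of \cite{TV1}.

\begin{lemma}\label{alg}
The matrices $A_i$ are symmetric, $\Pi(b_i-v_i)=\beta_i$, and $\Pi(\cL u)=0$ for every local $u$.
\end{lemma}
\begin{proof}
Let $\delta_m(x)$ be the change of $\xi_x$ in the move $m$, so that $\sum_x\delta_m(x)=0$. Multiplying $E_\nu[L(\xi_x\xi_0^T)]=0$ by $x_i$ and summing gives
\[
0=A_i-A_i^T+\sum_{m\in\mathcal M_0}E_\nu[c_m]\sum_{x,y}(x_i-y_i)\delta_m(x)\delta_m(y)^T=A_i-A_i^T .
\]
In any move, the change of $\sum_yy_in(y)$ is the sum of the displacements of the particles in direction $i$. Hence $A_i^T\kappa=\sum_xE_\nu[n(0)b_i\xi_x]$. Since $\kappa=\sum_xE_\nu[n(0)\xi_x]$, the second assertion follows.

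For the third, let $Q=\sum_{x\in\Lambda}\xi_x$ with $\Lambda$ a large cube, so that $\Pi(\cL u)=\langle u,\cL^*Q\rangle$. By conservation, $\cL^*Q$ has two kinds of terms. One is the generator of the untagged reversed process applied to $Q$, which is centered and depends on sites near $\partial\Lambda$. The others are products of a rate near the origin with some $\pm\xi_x$ near $\partial\Lambda$. All are orthogonal to $u$.
\end{proof}

By conservation there are local currents $j_i$ with $L\xi_0=\sum_i(\tau_{-e_i}j_i-j_i)$. A summation by parts in the definition of $A_i$ shows that each component $f$ of
\[
j_i^\perp=j_i-E_\nu[j_i]-A_i\xi_0
\]
satisfies
\begin{equation}\label{perp}
E_\nu[f]=0,\qquad\sum_xE_\nu[f\xi_x]=0 .
\end{equation}

\section{Passing the tag}

Consider marked configurations $(\eta,x)$, where $x$ is occupied by a particle, with the measure $\hat\nu=\nu\otimes(\text{counting measure})$. For $l\in\R^d$ and $u\in L^2(\nu_*)$ put
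\[
\phi(\eta,x)=l\cdot x+u(\tau_x\eta),\qquad\cD(\phi)=\sum_mE_*\big[c_m(l\cdot z_m+\nabla_mu)^2\big].
\]
By translation invariance, each single move or reversed move satisfies
\[
\int c_m\,[\phi(\eta^m,\sigma_m(x))-\phi(\eta,x)]^2\,d\hat\nu\le\cD(\phi).
\]
The \emph{swap} of a bond exchanges the contents of its two sites, mark included, if their states differ. Otherwise it does nothing. Swaps preserve $\hat\nu$. A \emph{word} is a finite sequence of swaps, moves and reversed moves, in which the number of letters other than swaps is bounded by a constant of the model. A word $\mathsf w$ and its initial segments are injective where defined, and change $\hat\nu$ by a bounded factor. So, by (H2), on the domain of $\mathsf w$,
\[
\|\phi\circ\mathsf w-\phi\|_{L^2(\hat\nu)}\le C\,\mathrm{length}(\mathsf w)\,\cD(\phi)^{1/2}.
\]

Let $x(\eta),y(\eta)$ be occupied sites, and let $r(\eta)$ be an integer with an exponential tail. Suppose that for each $r$ there is a list of at most $Cr^C$ words, of length at most $Cr^C$, such that whenever $r(\eta)=r$ one of them maps $(\eta,x(\eta))$ to $(\eta,y(\eta))$. The Schwarz inequality on each event $\{r(\eta)=r\}$ then gives
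\begin{equation}\label{words}
E_\nu|\phi(\eta,y(\eta))-\phi(\eta,x(\eta))|\le C\,\cD(\phi)^{1/2}.
\end{equation}
Below, $K_0$ is a large constant which depends only on the model.

\begin{lemma}\label{pass2}
Let $d\ge2$. Let $x(\eta)$ be the first occupied site among $0,e_1,2e_1,\dots$, and put $\tilde u(\eta)=u(\tau_{x(\eta)}\eta)$. Then $\tilde u\in L^1(\nu)$ and
\[
E_\nu|\tau_{e_i}\tilde u-\tilde u|\le C\|u\|_1,\qquad|l|^2\le C\,\cD(\phi).
\]
\end{lemma}
\begin{proof}
Integrability follows from the exponential tail of $|x(\eta)|$. Put $y(\eta)=e_i+x(\tau_{e_i}\eta)$. The difference in \eqref{words} has mean $l_i$, and equals $\tau_{e_i}\tilde u-\tilde u$ when $l=0$. It is thus enough to construct the words. Let $r(\eta)$ be the least $r$ such that $\Lambda_r$ contains $x$, $y$ and $K_0$ sites of each state.

Two unmarked sites are transposed by swapping forth and back along a path which avoids the mark. To transpose the marked site $x_1$ with a neighbor $x_2$, choose a site $z\neq x_2$ without a particle. Transpose $x_2$ and $z$, swap the bond $\{x_1,x_2\}$, and transpose $x_1$ and $z$. Repeating this along a path which avoids $z$, and then restoring the unmarked sites, we transpose the marked site with any other site. Hence any product of boundedly many transpositions is performed, with the mark carried along, by a word of polynomial length determined by boundedly many sites.

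If $\eta(x)=\eta(y)$, transposing $x$ and $y$ is enough. Suppose next that a move or reversed move $m$ turns a particle of state $\eta(x)$ into one of state $\eta(y)$ without displacing it. By transpositions which do not involve $y$, build the initial pattern of $m$ in a cube outside $\Lambda_r$, with the mark on that particle. Apply $m$, transpose the marked site with $y$, apply the reverse of $m$, and undo the first transpositions. The result is $(\eta,y)$. In general, by (H3), the mark is passed in this way through boundedly many particles of $\Lambda_r$.
\end{proof}

For $d=1$, number the particles from left to right and call the number of a particle its \emph{rank}. A move permutes the ranks of the particles in its cube. Let $\mathsf g\Z$, with $\mathsf g\ge0$, be the group generated by all the changes of rank which occur in moves. Let $\theta$ be the shift which brings the next particle on the right to the origin. Under $\nu_*$ it is a Bernoulli shift.

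\begin{lemma}\label{pass1}
Let $d=1$ and $j\in\mathsf g\Z$. Then $E_*|u\circ\theta^j-u|\le C_j\|u\|_1$.
\end{lemma}
\begin{proof}
The integers $j$ for which this holds form a group. Let $r(\eta)$ be the least $r$ such that $\Lambda_r$ contains $K_0$ sites of each state on each side of the origin. The mark has \emph{address} $(s,i)$ if it is on the $i$-th site of state $s$ from the left end of $\Lambda_r$. Swaps inside $\Lambda_r$ preserve the address. An \emph{insertion} removes the content of one site and reinserts it elsewhere, shifting the sites in between. It is a word of swaps determined by two sites.

Take a move or reversed move $m$ from $a$ to $a'$, and a particle of $a$ with the same state as the mark. A \emph{round} is the following. By insertions which do not cross the mark, build $a$ around the mark, with the mark on that particle, and build a copy of $a'$ to its right. Apply $m$ to the first block and its reverse to the second. On the unmarked configuration these two moves just interchange the blocks. So after boundedly many rounds, boundedly many insertions restore $\eta$, and they keep the address which has been reached.

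If $|S_*|=1$, one round changes the address by the change of rank of the chosen particle in $m$. Thus \eqref{words} applies to each generator of $\mathsf g\Z$.

If $|S_*|>1$, we show that the bound holds for $j=1$. Let $s'$ be the state of the next particle on the right. Perform the rounds along a path of positive length from $\eta(0)$ to $s'$ in the graph of (H3), with consecutive states distinct. Before the last round the state of the mark is not $s'$, so sites of state $s'$ can be inserted across it. Boundedly many such insertions make the final address equal to that of the next particle.
\end{proof}

\section{Central Limit Theorem for additive functionals}

Let $\cG$ be the space of $f\in L^2(\nu_*)$ for which there is a martingale $M$, an $L^2$ limit of martingales $M^{\nabla u}$ with $u\in D(\cL)$, such that
\[
\E_*\Big[\sup_{s\le t}\Big|\int_0^sf(\omega_r)\,dr-M_s\Big|^2\Big]=o(t).
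\]
Then $\E_*M_1^2\le\tn f^2$, so $\cG$ is closed for $\tn\cdot$. By the remark after \eqref{supu}, it contains $\cL u$ for every $u\in D(\cL)$. For $d=1$, let $O_t$ be the total change of rank of the tagged particle up to time $t$.

\begin{proposition}\label{mart}
Suppose that $d\ge2$ and $(X_t-vt)/\sqrt t$ is tight, or that $d=1$, $\mathsf g\ne0$ and $O_t/\sqrt t$ is tight. Then $H_{-1}\subset\cG$.
\end{proposition}
\begin{proof}
\emph{Step 1: the martingale.} Let $h\in H_{-1}$ and $u^\lambda=(\lambda-\cL)^{-1}h$. Then $\lambda\|u^\lambda\|^2+\|u^\lambda\|_1^2\le\|h\|_{-1}^2$. By Mazur's lemma, there are convex combinations $u_n$ of the $u^\lambda$, with $\lambda\le1/n$, which form a Cauchy sequence for $\|\cdot\|_1$. They satisfy $\cL u_n\to-h$ in $L^2$. Let $M=\lim M^{\nabla u_n}$. By \eqref{dynkin} and \eqref{KV},
\begin{equation}\label{R}
R_t:=\int_0^th(\omega_s)\,ds-M_t=\lim_n\,[u_n(\omega_0)-u_n(\omega_t)],\qquad\E_*R_t^2\le Ct .
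\end{equation}

\emph{Step 2: for every elementary martingale $N$,}
\begin{equation}\label{orth}
\E_*[R_tN_t]=o(t).
\end{equation}
Suppose first that $d\ge2$. By Lemma \ref{pass2}, $\tau_{e_i}\tilde u_n-\tilde u_n$ converges in $L^1(\nu)$ to a centered function. Summing along lattice paths, we see that
\[
U(\eta;x,y)=\lim_n\,[\tilde u_n(\tau_x\eta)-\tilde u_n(\tau_y\eta)]
\]
exists in $L^1(\nu)$. The ergodic theorem in each coordinate direction gives
\begin{equation}\label{sublin}
\max_{|x-y|\le r}E_\nu|U(\eta;x,y)|=o(r).
\end{equation}

Under $\PP_\nu$, let $X^x_t$ be the position of the particle which starts at $x$. Let $R^x$ and $N^x$ be the values of $R_t$ and $N_t$ for this particle, or zero if $x$ is initially vacant. For initially occupied $x,y$, \eqref{R} gives
\[
R^x-R^y=U(\eta_0;x,y)-U(\eta_t;X^x_t,X^y_t).
\]
Choose $x,y$ independently and uniformly in $\Lambda=\Lambda_{\sqrt t}$, and let $n(\cdot)$ refer to time zero. We claim that $n(x)n(y)(R^x-R^y)/\sqrt t\to0$ in probability. For the first term this is \eqref{sublin}. For the second, by tightness, both particles end in $\Lambda'=\lfloor vt\rfloor+\Lambda_{A\sqrt t}$ except on an event whose probability is small for large $A$. Distinct particles end at distinct sites, and $\eta_t$ has law $\nu$. So, off that event, the $L^1$ norm of the second term is at most
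\[
|\Lambda|^{-2}\sum_{x',y'\in\Lambda'}E_\nu|U(\eta;x',y')|=o(\sqrt t).
\]
This proves the claim. The product $(R^x-R^y)N^x/t$ is bounded in $L^{4/3}$, hence
\begin{equation}\label{diff}
|\Lambda|^{-2}\sum_{x,y\in\Lambda}\E_\nu[n(y)R^xN^x]-|\Lambda|^{-2}\,\E_\nu\Big[\sum_{y\in\Lambda}R^y\sum_{x\in\Lambda}N^x\Big]=o(t).
\end{equation}
Since $|\Lambda|^{-1}\sum_yn(y)\to\alpha$ in $L^4$, the first term is $\alpha^2\E_*[R_tN_t]+o(t)$. Each move makes only boundedly many of the $N^x$ jump. Thus $\sum_xN^x$ is a martingale with bounded jumps, which occur at rate at most $C|\Lambda|$, and its variance is at most $C|\Lambda|t$. The second term in \eqref{diff} is therefore $O(t|\Lambda|^{-1/2})$, and \eqref{orth} follows.

For $d=1$, work under $\PP_*$ with the particles of initial ranks $\mathsf gj$, $0\le j<\sqrt t$. Each of them sees a copy of the stationary environment process. Write $R^j,N^j,O^j$ for their functionals at time $t$. By Lemma \ref{pass1}, $S_j=\lim_n(u_n\circ\theta^{\mathsf gj}-u_n)$ is an ergodic sum of a centered integrable function, so $\max_{|j|\le r}|S_j|=o(r)$ almost surely. Moreover
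\[
R^j-R^0=S_j(\omega_0)-S_{j'}(\omega_t),\qquad j'=j+(O^j-O^0)/\mathsf g .
\]
By tightness this is $o(\sqrt t)$ in probability, uniformly in $j$. As before, $\E_*[R_tN_t]=\E_*[R^jN^j]=\E_*[R^0N^j]+o(t)$, and averaging over $j$ gives \eqref{orth}.

\emph{Step 3: conclusion.} Step 2 used only tightness, the fact that $u_n$ is Cauchy, and the last two relations in \eqref{R}. Up to a sign, these are preserved by time reversal. So \eqref{orth} also holds for every elementary martingale $\hat N$ of the reversed path $s\mapsto\omega_{t-s}$.

For local $g$, adding \eqref{dynkin} for the two directions of time gives
\[
\int_0^s(\cL+\cL^*)g(\omega_r)\,dr=-M_s^{\nabla g}-(\hat M^{\nabla g}_t-\hat M^{\nabla g}_{t-s}).
\]
Fix $\varepsilon>0$. Approximate $h$ in $H_{-1}$ by such a function, and $M$ by an elementary martingale. By \eqref{KV},
\[
R_s=N_s+(\hat N_t-\hat N_{t-s})+R'_s,\qquad\E_*\sup_{s\le t}|R'_s|^2\le\varepsilon^2t,
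\]
where $N$ and $\hat N$ are elementary, with jump functions which do not depend on $t$. Multiplying by $R_t$ at $s=t$, we get $\E_*R_t^2\le o(t)+C\varepsilon t$. Hence $\E_*R_t^2=o(t)$.

Finally, divide $[0,t]$ into $J$ equal intervals. Use the last bound at their endpoints, and fourth moments for the oscillations of $N$ and $\hat N$ inside them. This yields
\[
\E_*\sup_{s\le t}R_s^2\le o(t)+C\varepsilon^2t+C_\varepsilon\,tJ^{-1/2}.
\]
Let $t\to\infty$, then $J\to\infty$, and then $\varepsilon\to0$.
\end{proof}

\section{Boltzmann--Gibbs Principle}

In this section $d\ge2$. We write $\hat a(k)=\sum_xa(x)e^{-ik\cdot x}$, and integrals in $k$ are over $[-\pi,\pi]^d$.

A \emph{monomial of degree $p$} is a function $\vartheta(\eta(0))\prod_{i=1}^p\varphi_i(\eta(y_i))$, where the sites $y_i\neq0$ are distinct and the $\varphi_i$ are centered for $\pi$. Every local function is a sum of monomials. A \emph{divergence} is a finite linear combination of functions
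\[
f\cdot h_m,\qquad h_m=\frac{1\{\eta|_W=a\}}{\nu_*(a)}-\frac{1\{\eta|_W=a'\}}{\nu_*(a')},
\]
where $m$ is a move with $\nu_*(a)>0$ and $z_m=0$, and $f$ is a local function of the sites outside $W$. A change of variables gives
\begin{equation}\label{div}
|\langle fh_m,u\rangle|\le C\|f\|\,E_*[c_m(\nabla_mu)^2]^{1/2}.
\end{equation}
So divergences belong to $H_{-1}$. By conservation, $\Pi$ vanishes on them, and it also vanishes on monomials of degree at least two. Since $\Z^d\setminus\{0\}$ is connected, (H2) shows that permuting sites other than the origin changes a local function by a divergence.

\begin{lemma}\label{decomp}
Write $f\equiv g$ if $f-g$ is the sum of a divergence and of monomials of degree at least two.
\begin{itemize}
\item[(a)] A local $f$ with $E_*f=0$ is the sum of a divergence and of monomials of degree at least one.
\item[(b)] If a local $f$ satisfies \eqref{perp}, then $\tau_xf\equiv0$ for large $|x|$. The decompositions for different $x$ are translates of each other.
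\item[(c)] A local $f$ with $E_*f=0$ satisfies $f\equiv\Pi f\cdot\xi_{e_1}$.
\end{itemize}
\end{lemma}
\begin{proof}
If $m$ turns the particle at the origin from $s$ into $s'$ without displacing it, the part of degree zero of $h_m$ is $\alpha(1_s/\pi(s)-1_{s'}/\pi(s'))(\eta(0))$. By (H3) these functions span the centered functions of $\eta(0)$, which proves (a).

Let the cube of $m$ be far from the origin. Expanding $h_m$ in monomials, and moving those of degree one to a single site $y$, we get $\varphi_m(\eta(y))\equiv0$, where
\[
\varphi_m=\sum_{x\in W}\Big(\frac{1_{a(x)}}{\pi(a(x))}-\frac{1_{a'(x)}}{\pi(a'(x))}\Big).
\]
By definition, the conserved functions are those orthogonal in $L^2(\pi)$ to all the $\varphi_m$. Thus every centered $\varphi$ satisfies $\varphi(\eta(y))\equiv E_\pi[\varphi\xi]\cdot\xi_y$. This proves (b).

For (c), by (a) it is enough to consider $\vartheta(\eta(0))\varphi(\eta(y))$, and we may move $y$ far away. By (a) again, $\vartheta$ may then be replaced by its mean. Hence $f\equiv c\cdot\xi_{e_1}$ for some $c\in\R^q$, and applying $\Pi$ identifies $c$.
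\end{proof}

To estimate monomials we place their factors on disjoint sublattices, where they behave as independent random walks.

\begin{lemma}\label{free}
Fix $K>p\ge1$ and $\vartheta,\varphi_1,\dots,\varphi_p$. For $\mathbf x\in(\Z^d)^p$ let $\Phi_{\mathbf x}=\vartheta(\eta(0))\prod_i\varphi_i(\eta(Kx_i+ie_1))$. For finitely supported $a$,
\[
\Big\|\sum_{\mathbf x}a(\mathbf x)\Phi_{\mathbf x}\Big\|_{-1}^2\le C\int\frac{|\hat a(k_1,\dots,k_p)|^2}{|k_1|^2+\dots+|k_p|^2}\,dk_1\cdots dk_p .
\]
\end{lemma}
\begin{proof}
Let $u$ be local and $\psi(\mathbf x)=\langle u,\Phi_{\mathbf x}\rangle$. Increasing $x_i$ by $e_l$ changes $\psi$ by $\langle u'-u,\Phi_{\mathbf x}\rangle$, where $u'$ is $u$ composed with the transposition of $y=Kx_i+ie_1$ and $y+Ke_l$. By Bessel's inequality, the squares of these changes, summed over the other coordinates of $\mathbf x$, add up to at most $C\|u'-u\|^2$. Write each transposition as a product of swaps along a bounded path which avoids the origin. This gives $\sum|\nabla\psi|^2\le C\|u\|_1^2$. Conclude by Parseval's identity and the Schwarz inequality.
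\end{proof}

Thus a monomial of degree $p$ belongs to $H_{-1}$ if $pd\ge3$. By Lemma \ref{decomp}(c), every local $f$ with $E_*f=0$ satisfies
\begin{equation}\label{local}
f-\Pi f\cdot\xi_{e_1}\in H_{-1}\quad(d=2),\qquad f\in H_{-1}\quad(d\ge3).
\end{equation}

From now on in this section $d=2$. For $a\in\ell^2(\Z^2;\R^q)$ define the fields
\[
F_a=\sum_xa(x)\cdot\xi_x,\qquad Y(a)=\sum_{x\ne0}a(x)\cdot\xi_x+a(0)\cdot\xi_{e_1}.
\]
Both have $L^2$ norm at most $C\|a\|_{\ell^2}$. The proof of Lemma \ref{free}, with $\psi(x)=\langle u,\xi_x\rangle$ for $x\neq0$ and $\psi(0)=\psi(e_1)$, gives
\begin{equation}\label{Y}
\|Y(a)\|_{-1}^2\le C\int|\hat a(k)|^2|k|^{-2}\,dk .
\end{equation}
Let $\ell(k)=\log(10/|k|)$ on $[-\pi,\pi]^2$, extended periodically.

\begin{lemma}\label{logs}
Let $f$ be a local function. For all large $K$ there are $R$ and $C$ such that the following holds for finitely supported real $a$ which vanish on $\Lambda_R$. Suppose that $f$ satisfies \eqref{perp} and $h=\sum_xa(x)\tau_xf$, or that $E_*f=0$ and $h$ is a component of $f\sum_xa(x)\xi_x$. Then
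\[
\|h\|_{-1}^2\le C\int|\hat a(k)|^2\,\ell(Kk)\,dk .
\]
\end{lemma}
\begin{proof}
Decompose $f$ by Lemma \ref{decomp}(b) in the first case and by Lemma \ref{decomp}(a) in the second. For $r\in\{0,\dots,K-1\}^2$ put $a_r(x)=a(Kx+r)$. In each monomial, move the factors a bounded distance, onto the sublattices of Lemma \ref{free}. By \eqref{div} and the Schwarz inequality, all the divergences which appear contribute at most $C\|a\|_{\ell^2}$ to $\|h\|_{-1}$.

There remain finitely many sums as in Lemma \ref{free}, with $p\ge2$. Their coefficients are $a_r(x_p)1\{x_1=\dots=x_p\}$ in the first case, and $a_r(x_p)1\{x_1=\dots=x_{p-1}=0\}$ in the second. The Fourier transforms are $\hat a_r(k)$, with $k=k_1+\dots+k_p$ or $k=k_p$ respectively. In both cases $\sum_i|k_i|^2\ge c(|k_1|^2+|k|^2)$, and integration in $k_1$ gives the bound $C\int|\hat a_r|^2\ell$. Finally, $\sum_r\int|\hat a_r|^2\ell=\int|\hat a(k)|^2\ell(Kk)\,dk$.
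\end{proof}

\begin{theorem}[Boltzmann--Gibbs Principle]\label{BG}
There are $K$ and $C$ such that, for every $g:\Z^2\to\R^q$ with $\hat g$ bounded, $F_g\in D(\cL)$ and
\[
\cL F_g=Y(\mathcal Bg)+h_g,\qquad\text{where }\ \widehat{\mathcal Bg}(k)=iB(k)\hat g(k),
\]
\[
\|\cL F_g\|^2\le C\int|k|^2|\hat g|^2\,dk,\qquad\|h_g\|_{-1}^2\le C\int|k|^2|\hat g|^2\,\ell(Kk)\,dk .
\]
\end{theorem}
\begin{proof}
The operator $\cL$ is closed, and trigonometric polynomials are dense in $L^2(\ell(Kk)dk)$. So we may take $g$ finitely supported. Let $\gamma_z=\sum_{m:z_m=z}c_m$ for $z\neq0$, and $\partial_ig=g(\cdot+e_i)-g$. Separating the effect of a move from that of the shift which follows it, we find
\[
\cL F_g=\sum_{i,x}\partial_ig(x)\cdot\tau_xj_i+\sum_z\gamma_z\,F_{g(\cdot-z)-g}+f'_g .
\]
Here $f'_g$ is a function of the sites in a fixed cube, linear in the values of $\partial g$ in a fixed cube. Since $\sum_x\partial_ig(x)=0$, the currents may be centered, and the bound on $\|\cL F_g\|$ follows. Let
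\[
\mathcal Ag=\sum_iA_i\partial_ig+\sum_zE_*[\gamma_z]\,(g(\cdot-z)-g).
\]
By the symmetry of $A_i$,
\begin{align*}
\cL F_g-Y(\mathcal Ag)={}&\sum_i\sum_{x\notin\Lambda_R}\partial_ig(x)\cdot\tau_xj_i^\perp\\
&+\sum_z(\gamma_z-E_*\gamma_z)\sum_{x\notin\Lambda_R}(g(x-z)-g(x))\cdot\xi_x+f_g,
\end{align*}
with $f_g$ of the same type as $f_g'$. Lemma \ref{logs} bounds the two sums as required.

Every term of this identity other than $f_g$ has mean zero and is annihilated by $\Pi$. For $\cL F_g$ this is Lemma \ref{alg}, and for $Y(\mathcal Ag)$ it holds because $\sum_x\mathcal Ag(x)=0$. The same is then true of $f_g$, so $f_g\in H_{-1}$ by \eqref{local}. The $f_g$ range over a finite dimensional space, hence $\|f_g\|_{-1}\le C\|\partial g\|_{\ell^2}$.

Lastly, $\sum_zzE_*\gamma_z=v$, so the symbol of $\mathcal A$ is $iB(k)+O(|k|^2)$. The difference $Y(\mathcal Ag)-Y(\mathcal Bg)$ is thus bounded by \eqref{Y}.
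\end{proof}

\section{Central Limit Theorem for the Position of the Tagged Particle}

\begin{proof}[Proof of Theorems \ref{clt} and \ref{init} for $d\ge2$]
By \eqref{Xdec}, Theorem \ref{init} follows if $b_i-v_i\in\cG$ for each $i$. If $d\ge3$, then $b_i-v_i\in H_{-1}$ by \eqref{local}. Tightness follows from \eqref{KV}, and Proposition \ref{mart} applies.

Let $d=2$. By \eqref{local} and Lemma \ref{alg}, $b_i-v_i$ differs by an element of $H_{-1}$ from $\beta_i\cdot\xi_{e_1}=Y(a)$, where $\hat a\equiv\beta_i$. If $B\equiv0$, then $\beta_i=0$ and we argue as for $d\ge3$. Otherwise let $r\ge1$ be the maximal rank of $B(k)$, and let $P(k)$ be the $r$-th elementary symmetric function of its eigenvalues. This is a nonzero homogeneous polynomial of degree $r$. Where it does not vanish, it is the product of the nonzero eigenvalues, so these have modulus at least $c|k|\,|P(k/|k|)|$. Put $k_0=1/(10K)$ and
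\[
\mathcal Z=\{|k|>k_0\}\cup\{|P(k/|k|)|\le|k|^{1/4}\}.
\]
The zeros of $P$ on the unit circle have order at most $r$. So for $s\le k_0$, the set $\mathcal Z\cap\{|k|=s\}$ has angular measure at most $Cs^{1/(4r)}$. Hence $\int_{\mathcal Z}|k|^{-2}dk<\infty$, and by \eqref{Y} the part of $Y(a)$ with frequencies in $\mathcal Z$ belongs to $H_{-1}$.

For $\delta=2^{-j}k_0$, $j\ge0$, let $f_\delta$ be the part of $Y(a)$ with frequencies in $\{\delta/2<|k|\le\delta\}\setminus\mathcal Z$. The gas is not resonant, so $\beta_i$ lies in the range of $B(k)$ for almost every $k$. On this set let $\hat g(k)$ be the solution of least norm of $iB(k)\hat g(k)=\beta_i$, and let $\hat g=0$ elsewhere. Then $g$ is real and $|\hat g|\le C\delta^{-5/4}$. Theorem \ref{BG} gives
\begin{equation}\label{shell}
f_\delta=\cL F_g-h_g,\qquad\|F_g\|\le C\delta^{-1/4},\quad\|\cL F_g\|\le C\delta^{3/4},\quad\|h_g\|_{-1}\le C\delta^{1/4}.
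\end{equation}
By \eqref{dynkin}, \eqref{supu} and \eqref{KV},
\[
\E_*\Big[\sup_{s\le t}\Big(\int_0^sf_\delta(\omega_r)\,dr\Big)^2\Big]\le C(\delta^{-1/2}+t\delta^{1/2}).
\]
The left hand side is also at most $t^2\|f_\delta\|^2\le Ct^2\delta^2$. Using the first bound for $t\ge1/\delta$ and the second for $t\le1/\delta$, we obtain $\tn{f_\delta}\le C\delta^{1/4}$, which is summable over $j$.

It follows that $\tn{b_i-v_i}<\infty$ for $i=1,2$, so $(X_t-vt)/\sqrt t$ is tight. Proposition \ref{mart} now gives $H_{-1}\subset\cG$, and then $f_\delta\in\cG$ by \eqref{shell}. Since $\cG$ is closed, $b_i-v_i\in\cG$. This proves Theorem \ref{init}.

The martingale $M$ has stationary ergodic increments, so it satisfies the invariance principle, and even does so for almost every initial configuration \cite[Chapter 2]{KLO}. This gives the convergence in Theorem \ref{clt}. Finally, $l\cdot Dl=\E_*(l\cdot M_1)^2$ is a limit of numbers $\cD(\phi)$ with $\phi=l\cdot x+u(\tau_x\eta)$. By Lemma \ref{pass2} it is at least $c|l|^2$.
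\end{proof}

\section{Dependence on the initial configuration in dimension one}

Let $d=1$. As in \cite{G,JL} we express $X_t$ through the current and the density, but the changes of rank must now be taken into account.

\begin{lemma}\label{rank}
There is a martingale $M^\psi$ such that $\E_*\sup_{s\le t}|O_s-M^\psi_s|^2=o(t)$.
\end{lemma}
\begin{proof}
If $\mathsf g=0$, then $O\equiv0$. Otherwise let $\Delta_m(x)$ be the change of rank of the particle at $x$ in the move $m$. The drift of $O_t$ is $\mathsf o=\sum_mc_m\Delta_m(0)$, and
\[
\alpha\langle\mathsf o,u\rangle=\sum_{m\in\mathcal M_0}E_\nu\Big[c_m\sum_{x\in W}n(x)\Delta_m(x)u(\tau_x\eta)\Big].
\]
Group the particles in $W$ according to their rank modulo $\mathsf g$. The move permutes the ranks within each group, so the $\Delta_m(x)$ add up to zero in each group. The inner sum is therefore a combination of differences $u(\tau_x\eta)-u(\tau_y\eta)$, with $x$ and $y$ in the same group. By Lemma \ref{pass1}, $\mathsf o\in H_{-1}$. Then $O_t/\sqrt t$ is tight by \eqref{KV}, and $\mathsf o\in\cG$ by Proposition \ref{mart}.
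\end{proof}

Take for $j_1$ the rate at which $\xi$ crosses the bond $[0,1]$, so that $\kappa\cdot E_\nu j_1=\alpha v$. Define $H_t(x)\in\R^q$ by requiring that $H_0(0)=0$, that $H_t(x)-H_t(x-1)=\xi(\eta_t(x))$, and that $H_0(x)-H_t(x)$ be the net amount of $\xi$ which has crossed $[x,x+1]$ by time $t$, minus $tE_\nu j_1$. Real arguments are rounded down. Under $\PP_\nu$, $H$ has stationary increments in space and time. Under $\PP_*$, give rank zero to the tagged particle at time zero. A particle at $x$ at time $t$ then has rank $\alpha(x-vt)+\kappa\cdot H_t(x)$, so
\begin{equation}\label{rel}
\alpha(X_t-vt)=O_t-\kappa\cdot H_t(X_t).
\end{equation}

\begin{lemma}\label{char}
Let $A_1w=\lambda w$. Under $\PP_\nu$, as $t\to\infty$, $w\cdot H_t(\lambda t)$ is $O(\sqrt t)$ in $L^4$ and $o(\sqrt t)$ in $L^2$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. For $\varepsilon\in(0,1]$ put
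\[
\chi_s(y)=\Gamma\Big(\frac{y+1-\lambda s}{\varepsilon t}\Big)-\Gamma\Big(\frac{y-\lambda s}{\varepsilon t}\Big),\qquad\bar H_s=\sum_y\chi_s(y)\,w\cdot H_s(y).
\]
Since $\nu$ is a product measure, $\bar H_s-w\cdot H_s(\lambda s)$ is $O(\sqrt{\varepsilon t})$ in $L^4$. The martingale part of $\bar H$ has jumps of size $O(1/\varepsilon t)$, which occur at rate $O(\varepsilon t)$. In its drift write $w\cdot(j_1-E_\nu j_1)=\lambda w\cdot\xi_0+f$, with $f=w\cdot j_1^\perp$. After a summation by parts, the terms in $\xi$ cancel those coming from $\partial_s\chi_s$, up to coefficients $O((\varepsilon t)^{-2})$. Hence, in $L^4$,
\[
\bar H_t-\bar H_0=-\mathcal I+O_\varepsilon(1),\qquad\mathcal I=\int_0^t\sum_y\chi_s(y)\,\tau_yf(\eta_s)\,ds .
\]
By stationarity $\mathcal I$ is $O(\sqrt{t/\varepsilon})$ in $L^4$, and $\varepsilon=1$ gives the first claim. For the second it is enough to show that $\mathcal I=o(\sqrt t)$ in $L^2$, for fixed $\varepsilon$.

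This is the classical Boltzmann--Gibbs Principle, and we include the argument. With no tagged site, the proof of Lemma \ref{decomp}(b) is valid on $\Z$. It writes $f$ as a divergence plus monomials of degree at least two. Averaging the position of the rightmost factor of a monomial over $J$ sites changes it by a divergence. What is left has $L^2$ norm $O(J^{-1/2})$ and orthogonal translates, so it contributes at most $C_\varepsilon\sqrt{t/J}$. For the divergence, freeze $\chi_s$ on $J'$ equal time intervals, at a cost $C_{\varepsilon,J}\sqrt t/J'$. Each interval then contributes $O_{\varepsilon,J}(1)$, by \eqref{div} and \eqref{KV} for the process $\eta_t$. Let $t$, $J'$ and $J$ tend to infinity in this order.
\end{proof}

\begin{proof}[Proof of Theorems \ref{clt} and \ref{init} for $d=1$]
Since $\PP_*\le\alpha^{-1}\PP_\nu$, estimates on $H$ may be proved under $\PP_\nu$. Let
\[
Z_s=\kappa\cdot H_s(vs)+\alpha I_s=\sum_l(\kappa\cdot w_l)\,w_l\cdot\big[H_s(vs)-H_0((v-\lambda_l)s)\big].
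\]
By Lemma \ref{char} and the stationarity of increments, $\E_\nu Z_s^2=o(s)$, and $\E_\nu|Z_s-Z_{s'}|^4\le C|s-s'|^2$ for $|s-s'|\ge1$. The oscillation of $Z$ on a unit interval has bounded fourth moment. By the maximal inequality of \cite{Mo}, its oscillation on an interval of length $s\ge1$ has fourth moment at most $Cs^2$. Dividing $[0,t]$ as at the end of the proof of Proposition \ref{mart}, we get $\E_\nu\sup_{s\le t}Z_s^2=o(t)$.

For $\varepsilon>0$ let
\[
\Xi_t=\sup_{s\le t}\,\sup_x\,\big(|\kappa\cdot(H_s(x)-H_s(vs))|-\varepsilon|x-vs|\big)^+ .
\]
On a unit time interval this supremum has an exponential tail. Indeed, Cram\'er's bound applies at the initial time, and the number of later moves near each site is dominated by a Poisson variable. So $\Xi_t$ is $O(\log t)$ in $L^2$. By \eqref{rel}, for $s\le t$,
\[
|\alpha(X_s-vs-I_s)-O_s|\le|Z_s|+\Xi_t+\varepsilon|X_s-vs| .
\]
Taking $\varepsilon=\alpha/2$ shows that $\sup_{s\le t}|X_s-vs|$ is $O(\sqrt t)$ in $L^2$. Letting $\varepsilon\to0$ and using Lemma \ref{rank}, we obtain Theorem \ref{init} with $M=M^\psi/\alpha$.

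By Donsker's theorem, $I_{tN}/\sqrt N$ converges to a Brownian motion with variance $\alpha^{-2}\sum_l(\kappa\cdot w_l)^2|v-\lambda_l|$. The process $I$ is a function of $\eta_0$, while the invariance principle for $M$ holds conditionally on $\eta_0$. The two limits are therefore independent, and Theorem \ref{clt} follows.
\end{proof}

\section{Superdiffusivity at resonance}

\begin{proof}[Proof of Theorem \ref{super}]
For the upper bound, split $Y(a)=\beta_i\cdot\xi_{e_1}$ at the frequency $|k|=t^{-1/2}$. The high frequencies have squared $H_{-1}$ norm $O(\log t)$, by \eqref{Y}, and the low ones have squared $L^2$ norm $O(1/t)$. Now use \eqref{local}, \eqref{KV} and \eqref{Xdec}.

For the other assertions we use a test function made of resonant modes, in the spirit of \cite{LQSY,LRY,TV2}. Let $P_0(k)$ be the orthogonal projection on $\ker B(k)$. It is even and homogeneous of degree zero. Fix $i$ such that $P_0\beta_i\ne0$ on a set of positive measure, and put $f=b_i-v_i$. For small $\delta$, let $\mu=\log\log(1/\delta)$ and $F=F_g$, where
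\[
\hat g(k)=\frac{P_0(k)\beta_i}{|k|^2\log(1/|k|)}\,1\{\delta\le|k|\le k_0\}.
\]
Then $\mathcal Bg=0$. Since $\|F\|_1^2=-\langle F,\cL F\rangle$, Theorem \ref{BG} gives
\begin{equation}\label{test1}
\|F\|_1^2\le\|\cL F\|_{-1}^2\le C\mu,\qquad\|F\|^2\le C\delta^{-2}.
\end{equation}
On the other hand,
\[
\langle F,\beta_i\cdot\xi_{e_1}\rangle=\beta_i\cdot g(e_1)=\frac1{4\pi^2}\int_{\delta\le|k|\le k_0}\frac{|P_0(k)\beta_i|^2\cos k_1}{|k|^2\log(1/|k|)}\,dk\ge c\mu .
\]
By \eqref{local} and \eqref{test1}, $\langle F,f\rangle$ differs from this by $O(\sqrt\mu)$. So, for small $\delta$,
\begin{equation}\label{test2}
\langle F,f\rangle\ge c\mu .
\end{equation}

\emph{The variance.} Let $V_s=\int_0^se^{r\cL^*}f\,dr$, so that $\partial_sV=f+\cL^*V$. Then
\[
\E_*\Big(\int_0^tf(\omega_s)\,ds\Big)^2=2\int_0^t\langle f,V_s\rangle\,ds=\|V_t\|^2+2\int_0^t\|V_s\|_1^2\,ds,
\]
while $t\langle F,f\rangle=\langle F,V_t\rangle-\int_0^t\langle\cL F,V_s\rangle\,ds$. By the Schwarz inequality,
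\[
\E_*\Big(\int_0^tf(\omega_s)\,ds\Big)^2\ge\frac{t^2\langle F,f\rangle^2}{\|F\|^2+t\|\cL F\|_{-1}^2}.
\]
With $\delta=t^{-1/2}$ this is at least $ct\log\log t$. The martingale in \eqref{Xdec} has variance $O(t)$, so the lower bound follows.

\emph{Proof of \eqref{escape}.} Drop the index $i$ from $X$, $v$ and $z_m$. Fix a real $\zeta\ne0$, and put
\[
k=\zeta/\sqrt t,\qquad E_s=e^{ik(X_s-vs)},\qquad\mathsf m_t(u)=\frac1t\int_0^t\E_*[E_s\,u(\omega_s)]\,ds .
\]
For $u\in D(\cL)$, the derivative of $\E_*[E_su(\omega_s)]$ is $\E_*[E_s\cL_ku(\omega_s)]$, where
\[
\cL_ku=\sum_mc_m(e^{ikz_m}u\circ T_m-u)-ikvu=\cL u+ik\,\mathcal Vu+O(k^2\|u\|)
\]
and $\mathcal Vu=\sum_mc_mz_m\,u\circ T_m-vu$. Integrating in time,
\begin{equation}\label{twist}
\sqrt t\,\mathsf m_t(\cL u)+i\zeta\,\mathsf m_t(\mathcal Vu)=O(t^{-1/2}).
\end{equation}
In particular $\mathsf m_t(\cL u)\to0$. We have $|\mathsf m_t(u)|\le\|u\|$ and, by ergodicity, the range of $\cL$ is dense in the centered functions. Hence
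\begin{equation}\label{erg}
\mathsf m_t(u)-E_*[u]\,\mathsf m_t(1)\to0\qquad\text{for every }u\in L^2(\nu_*).
\end{equation}

The function $G_s=\E_*[E_s\,|\,\omega_s=\cdot\,]$ evolves by the transpose of $\cL_k$, with $G_0=1$. Therefore
\[
\partial_s\|G_s\|^2=-\sum_mE_*\big[c_m|e^{-ikz_m}G_s\circ T_m-G_s|^2\big],
\]
the sum being over reversed moves. As $|G_s|\le1$, this gives $\int_0^t\|G_s\|_1^2\,ds\le C(1+\zeta^2)$. Consequently $\sqrt t\,|\mathsf m_t(h)|\le C_\zeta\|h\|_{-1}$ for $h\in H_{-1}$.

Now take $u=F$ in \eqref{twist}, with $\delta$ small and fixed. By \eqref{test1} and \eqref{test2},
\[
E_*[\mathcal VF]=\langle F,f\rangle+\sum_mE_*[c_mz_m\nabla_mF]\ge c\mu .
\]
Together with \eqref{erg}, this yields $\limsup_t|\mathsf m_t(1)|\le C_\zeta\,\mu^{-1/2}$. Letting $\delta\to0$, we find that $\mathsf m_t(1)\to0$ for every $\zeta\ne0$. Integration in $\zeta$ against the standard Gaussian density gives
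\[
\frac1t\int_0^t\E_*\big[e^{-(X_s-vs)^2/2t}\big]\,ds\to0,
\]
which implies \eqref{escape}.
\end{proof}

\end{document}
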